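\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\clique}[1]{K^{(k)}_{#1}}
\newcommand{\sx}{K^{(k)}_{k+1}}

\title{Simplex Decompositions of Dense Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hypergraph analogue of Nash-Williams' problem on triangle decompositions asks which minimum codegree forces a large divisible $k$-uniform hypergraph to decompose into copies of the simplex $\sx$. We show that, for every $k\ge 2$, the threshold lies between $1-2^{-k}$ and $1-2^{-k}/(6k)$. Thus its distance from $1$ is $2^{-k+O(\log k)}$, although minimum codegree $(1-1/k)n$ already puts every edge in a simplex. The lower bound comes from a parity obstruction. We also show that the exponential behaviour survives when divisibility is disregarded: the threshold for fractional simplex decompositions is $1-2^{-\Theta(k)}$. So the exponential dependence on $k$ in the theorems of Dukes and of Barber, K\"uhn, Lo, Montgomery and Osthus is unavoidable. It follows that the fractional $\clique r$-decomposition threshold is $1-(k/2r)^{\Theta(k)}$, uniformly over all $r>k\ge2$.
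\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Decomposition thresholds}
Write $\clique r$ for the complete $k$-uniform hypergraph (or \emph{$k$-graph}) on $r$ vertices. A \emph{$\clique r$-decomposition} of a $k$-graph $G$ is a partition of its edges into copies of $\clique r$. In a \emph{fractional} decomposition the copies instead receive non-negative weights, with total weight $1$ on each edge. A decomposition can only exist if $G$ is \emph{$\clique r$-divisible}, meaning that $\binom{r-i}{k-i}$ divides the degree of every $i$-set of vertices, for $0\le i<k$. Keevash~\cite{K14} proved that divisibility suffices for large complete hypergraphs, and for those which are very nearly complete.

How far from complete may $G$ be? Let $\delta_{k-1}(G)$ be the \emph{minimum codegree} of $G$, that is, the least number of edges containing a set of $k-1$ vertices. For $F=\clique r$, the \emph{decomposition threshold} $\delta_F$ is the infimum of those $c$ for which every sufficiently large $F$-divisible $k$-graph with $\delta_{k-1}(G)\ge c|V(G)|$ has an $F$-decomposition. The \emph{fractional threshold} $\delta^*_F$ is defined in the same way for fractional decompositions, with no divisibility assumption. See~\cite{GKO} for a survey.

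For triangles both thresholds equal $3/4$, by the recent proof of Nash-Williams' conjecture by Delcourt and Postle~\cite{DPNW}. For larger graph cliques they are $1-\Theta(1/r)$, by work of Montgomery~\cite{Mont}; the implied constant is open (see~\cite{DHLP}). For hypergraphs, Dukes~\cite{Dukes} and Barber, K\"uhn, Lo, Montgomery and Osthus~\cite{BKLMO} respectively showed that
\begin{equation}\label{old}
1-\delta^*_{\clique r}\ge \frac{1}{2\cdot 3^k\binom rk^2}
\qquad\text{and}\qquad
1-\delta^*_{\clique r}\ge \frac{k!}{2^{k+3}k^2r^{2k-1}}.
\end{equation}
Glock, K\"uhn, Lo and Osthus~\cite{GKLO} obtained a bound of the latter shape for $\delta_{\clique r}$. For fixed $k$, the exponent of $r$ is now known. Delcourt, Lesgourgues and Postle~\cite{DLP} and Henderson and Postle~\cite{HP} proved that both thresholds are at most $1-c_{k,\eps}/r^{k-1+\eps}$. On the other side, there are $\clique r$-free $k$-graphs of minimum codegree $(1-O_k(r^{1-k}\log r))n$ (see~\cite{KMV,GKLO}).

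\subsection{Decompositions into simplices}
The direct generalisation of the triangle is the \emph{simplex} $\sx$. Here the known bounds are very far apart. In~\cite{BKLMO} this case is singled out, and the second bound in~\eqref{old} is sharpened to $1/(k^2(k+1)2^{2k+1})$. All the upper bounds on the thresholds are exponentially close to $1$. In contrast, minimum codegree $(1-1/k)n$ ensures that every edge lies in a simplex, so constructions based on a lack of cliques cannot give a lower bound above $1-1/k$. For large $k$ we know of no earlier lower bound of any kind which exceeds this value.

Our main result shows that the truth is exponential, and identifies the base.

\begin{theorem}\label{main}
For every $k\ge2$,
\[
1-\frac1{2^k}\;\le\;\delta_{\sx}\;\le\;1-\frac{1}{6k\,2^k}.
\]
\end{theorem}

When $k=2$ the lower bound is the value $3/4$ of Nash-Williams. It comes from a parity obstruction, so it says nothing about fractional decompositions, and one might hope that these exist at codegree $(1-k^{-O(1)})n$. Our second result rules this out.

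\begin{theorem}\label{frac}
For every $k\ge2$,
\[
1-300\,k^{5/2}\Big(\frac34\Big)^{k/4}\;\le\;\delta^*_{\sx}\;\le\;1-\frac{1}{4k\,2^k}.
\]
\end{theorem}

Since $\clique r$ has a fractional simplex decomposition, the lower bound applies to all larger cliques as well. This gives the order of $\log(1-\delta^*_{\clique r})$ for all values of the parameters.

\begin{corollary}\label{allr}
There is an absolute constant $c>0$ such that, for all $r>k\ge2$,
\[
(k/2r)^{6k}\le 1-\delta^*_{\clique r}\le (k/2r)^{ck}.
\]
\end{corollary}

We do not determine either threshold exactly. It would be very interesting to remove the factor $6k$ in Theorem~\ref{main}, and in particular to decide whether $\delta_{\sx}=1-2^{-k}$ for large $k$. In Theorem~\ref{frac} the base of the exponential is only located between $(4/3)^{1/4}\approx1.07$ and $2$.

\subsection{Related methods and organisation of the paper}
The upper bound in Theorem~\ref{main} uses two results as black boxes: the refined omni-absorbers of Delcourt and Postle~\cite{DPref}, and the form of the nibble given by Keevash~\cite{K24}. The plan of moving an omni-absorber into a non-complete host by means of private gadgets is that of~\cite{DKP,HP}. Our contribution there is a set of gadgets whose cost matches the lower bound up to a factor $O(k)$. They are made from octahedra, which have been used in design theory since~\cite{GJ}. The fractional upper bound combines the edge-gadget of~\cite{BKLMO} with a perturbation argument in the style of~\cite{Dukes}. Zero-sum hypergraphs over $\F_2^d$, which underlie our parity obstruction, were used by Sidorenko~\cite{Sid} for codegree Tur\'an densities, and similar ones by Wild~\cite{Wild} to bound coboundary expansion.

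We sketch the arguments in Section~\ref{sketch}. Sections~\ref{sec:approx} and~\ref{sec:embed} provide approximate decompositions and an embedding lemma. The two bounds in Theorem~\ref{main} are proved in Sections~\ref{sec:absorb} and~\ref{sec:parity}. Section~\ref{sec:space} completes the proof of Theorem~\ref{frac}, and Section~\ref{sec:allr} deduces Corollary~\ref{allr}.

\subsection{Notation}
Throughout, $k\ge 2$ and $V$ is a set of $n$ vertices. Asymptotic notation in the proofs refers to $n\to\infty$ with $k$ fixed. We identify a $k$-graph with its edge set and with its characteristic vector, so that $k$-graphs can be added and subtracted. For a $(k+1)$-set $K$, we write $\partial K$ for the simplex formed by its $k$-subsets. \emph{Decomposable} always refers to decompositions into simplices.

For an integer vector $J$ indexed by the $k$-subsets of $V$, let $d_J(U):=\sum_{e\supseteq U}J(e)$. We call $J$ \emph{divisible} if $k+1-|U|$ divides $d_J(U)$ whenever $|U|\le k$. Simplices are divisible, and so are sums and differences of divisible vectors.

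Given a $k$-set $e$ and a vertex $v\notin e$, the \emph{cone} over $e$ with \emph{apex} $v$ is
\[
C(e,v):=\partial(e\cup\{v\})\setminus\{e\}.
\]
A multi-$k$-graph on $V$ is \emph{$\theta$-bounded} if every $(k-1)$-set lies in at most $\theta n$ of its edges, counted with multiplicity. Let
\[
\delta_0:=\frac1{6k2^k}\qquad\text{and}\qquad\rho:=\frac1{36(k+1)^2}.
\]
We say \emph{sparse} for $O(n^{-\rho})$-bounded.

\section{Sketch of proof}\label{sketch}

Take $k+1$ disjoint pairs of vertices. The $k$-sets meeting each pair at most once form an \emph{octahedron}, which has two different simplex decompositions. Each of its vertices lies in $k2^{k-1}$ edges, so octahedra can be built greedily when the proportion of missing edges at every $(k-1)$-set is somewhat less than $1/(k2^{k-1})$. To prove the upper bound in Theorem~\ref{main}, we show that no more expensive structure is needed. We start with an absorber in the complete $k$-graph, which may well use non-edges of $G$. Each of its edges is represented by a cone inside $G$, and each simplex that it might use is simulated by $k+2$ octahedra.

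For the lower bound we label the vertices by elements of $\F_2^k$ and delete the $k$-sets whose labels sum to zero. In any decomposition, the number of simplices containing a given set of at most $k$ vertices is determined by $G$. We find a combination of these numbers to which every remaining simplex contributes an even amount. By changing a few edges of $G$ we can make this combination odd.

To prevent a fractional decomposition we seek a weighting $w$ of the $k$-sets whose sums over simplices are, on average, exponentially smaller than $w$ itself. Split the vertices into two sides. There is a weighting which depends only on the number of vertices on each side, alternates in sign, and cancels on all simplices except those at the two ends of a chosen range. By itself it gains only a polynomial factor. We multiply it by a sum of random signs placed on a few subsets of each side, which preserves the cancellation. In the middle of the range a set typically contains about one signed subset on each side. At either end, one side contains exponentially many, and we gain from square-root cancellation among them.

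\section{Fractional and approximate decompositions}\label{sec:approx}

The case $\beta=1/2$ of the following lemma is the upper bound in Theorem~\ref{frac}.

\begin{lemma}\label{fracupper}
Let $0<\beta\le1/2$ and $\delta:=\beta/(k2^{k+1})$. Every $k$-graph $G$ on $n\ge k$ vertices with $\delta_{k-1}(G)\ge(1-\delta)n$ has a fractional simplex decomposition $\omega$ such that $|(n-k)\omega(K)-1|\le\beta/(1-\beta)$ for every simplex $K$ of $G$.
\end{lemma}

\begin{proof}
Each $(k-1)$-set lies in at most $\delta n-k+1$ non-edges. In particular $n\ge(k-1)/\delta>2k$. Also, for each $e\in G$, at most $k(\delta n-k+1)\le k\delta(n-k)$ vertices $v\notin e$ fail to form a simplex with $e$. All norms in this proof are maximum norms.

For a function $x$ on the $(k+1)$-subsets of $V$, let $(\mathsf Ax)(e)$ be the average of $x(e\cup\{v\})$ over $v\notin e$. We first construct a right inverse of $\mathsf A$. For $0\le j\le k$, let
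\[
\alpha_j:=\frac{(-1)^{k-j}}{(k+1)\binom kj}.
\]
Then $(k+1)\alpha_k=1$, and $(k-i)\alpha_{i+1}+(i+1)\alpha_i=0$ for $i<k$. Consequently, if $e$ and $f$ are $k$-subsets of a $(2k+1)$-set $J$, then
\begin{equation}\label{gadget}
\sum_{f\subset K\subset J,\ |K|=k+1}\alpha_{|e\cap K|}=\mathbf 1_{\{e=f\}}.
\end{equation}
Let $J_e$ be a uniformly random $(2k+1)$-subset of $V$ containing $e$. For a function $z$ on $k$-sets, define
\[
(\mathsf Tz)(K):=(n-k)\sum_e z(e)\,\alpha_{|e\cap K|}\,\mathbb P(K\subset J_e).
\]
By~\eqref{gadget}, $\mathsf{AT}z=z$. For fixed $K$ there are $\binom{k+1}j\binom{n-k-1}{k-j}$ sets $e$ with $|e\cap K|=j$, and each of them has $\mathbb P(K\subset J_e)=\binom{k+1}{j}/\binom{n-k}{k+1-j}$. The absolute values of their coefficients in $(\mathsf Tz)(K)$ therefore sum to $\binom{k+1}j$. Hence $\|\mathsf Tz\|\le2^{k+1}\|z\|$.

Let $\mathsf P$ be the operator which sets a function to zero on the $(k+1)$-sets not spanning a simplex of $G$. Regard $z\in\R^{G}$ as vanishing on non-edges, and let $\mathsf Bz$ be the restriction of $\mathsf{APT}z$ to $G$. Then
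\[
\|z-\mathsf Bz\|\le k\delta\|\mathsf Tz\|\le\beta\|z\|,
\]
so $\mathsf B$ is invertible and $\|\mathsf B^{-1}\|\le1/(1-\beta)$. The restriction of $1-\mathsf{AP}1$ to $G$ has norm at most $k\delta$. Let $z$ be its preimage under $\mathsf B$. Then $\|\mathsf Tz\|\le\beta/(1-\beta)\le1$, and $x:=\mathsf P(1+\mathsf Tz)$ satisfies $\mathsf Ax=1$ on $G$. So we may take $\omega:=x/(n-k)$.
\end{proof}

We use the following case of the nibble.

\begin{theorem}[Keevash {\cite[Lemma 2.4]{K24}}]\label{nibble}
Let $n$ be sufficiently large and let $G$ be a $k$-graph on $V$ with more than $\frac12\binom nk$ edges. Let $\mathcal H$ be a set of simplices of $G$ such that every edge of $G$ lies in $(1\pm n^{-1/3})n/2$ members of $\mathcal H$. Then $\mathcal H$ contains a set of edge-disjoint simplices for which the uncovered edges of $G$ form an $n^{-3(k+1)\rho}$-bounded $k$-graph.
\end{theorem}

\begin{corollary}\label{approx}
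If $n$ is sufficiently large and $G$ is a $k$-graph on $V$ with $\delta_{k-1}(G)\ge(1-\delta_0)n$, then $G\setminus L$ is decomposable for some $n^{-3(k+1)\rho}$-bounded $L\subseteq G$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{fracupper} with $\beta=1/3$, so that $\omega(K)\le 3/(2(n-k))$. Put each simplex $K$ of $G$ into $\mathcal H$ independently with probability $n\omega(K)/2\le1$. Every edge lies in $n/2$ members of $\mathcal H$ in expectation. By Chernoff's inequality, Theorem~\ref{nibble} applies with high probability.
\end{proof}

\section{Embedding gadgets}\label{sec:embed}

A \emph{gadget} is a non-empty $k$-graph $\Gamma$, together with a set $Z\subset V(\Gamma)$ of \emph{roots} and a $k$-graph $B$ on $Z$ called the \emph{base}. We require that, for every $f\in\Gamma$, the set $f\cap Z$ has size less than $k$ and lies in an edge of $B$. The vertices outside $Z$ are \emph{new}. For example, $C(e,v)$ is a gadget with root set $e$ and base $\{e\}$. The next lemma is a standard random greedy argument.

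\begin{lemma}\label{embed}
For every gadget $(\Gamma,Z,B)$, with $h$ new vertices say, there is a constant $c_\Gamma$ such that the following holds for large $n$. Let $0<\gamma\le1$ and $n^{-1/2}\le\theta\le\gamma^2/c_\Gamma$. Let $\phi_1,\dots,\phi_t:Z\to V$ be injections such that $\sum_i\phi_i(B)$ is $\theta$-bounded. For each $i$, let $\Phi_i$ be a set of at least $\gamma n^h$ injections $V(\Gamma)\to V$ extending $\phi_i$. Then there are $\psi_i\in\Phi_i$ such that the $k$-graphs $\psi_i(\Gamma)$ are pairwise edge-disjoint and their union is $(c_\Gamma\theta/\gamma)$-bounded.
\end{lemma}

\begin{proof}
Let $g$ be the number of edges of $\Gamma$. Put $\mu:=2^{k+1}k!\,g\theta/\gamma$ and $c_\Gamma:=2^{k+4}k!\,g^2$. Choose $\psi_1,\psi_2,\dots$ in turn, each uniformly among the members of $\Phi_i$ whose images avoid the edges used so far. Stop if the used edges cease to be $3\mu$-bounded.

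Every edge of $\Gamma$ has a new vertex. So, until we stop, at most $3\mu gn^h\le\gamma n^h/2$ members of $\Phi_i$ are excluded. Fix $f\in\Gamma$ and a $k$-set $e$, and let $j:=|f\cap Z|$. Given the earlier choices, the probability that $\psi_i(f)=e$ is at most $2k!\,n^{j-k}/\gamma$, and it is zero unless $\phi_i(f\cap Z)\subset e$. Since $f\cap Z$ lies in an edge of $B$, each $j$-set equals $\phi_i(f\cap Z)$ for at most $\theta n^{k-j}$ indices $i$. So these upper bounds on the probabilities sum over $i$ to at most $\mu/g$.

Now fix a $(k-1)$-set $S$. Let $X_i\in[0,g]$ count the edges of $\psi_i(\Gamma)$ containing $S$, with $X_i:=0$ if we have stopped. By the previous paragraph, the conditional expectations of the $X_i$ are bounded by constants whose sum is at most $\mu n$. Since $\exp(x)\le1+2x$ on $[0,1]$, we get $\E\exp(\sum_iX_i/g)\le\exp(2\mu n/g)$. Hence
\[
\mathbb P\Big(\sum_iX_i>3\mu n\Big)\le\exp(-\mu n/g)\le\exp(-\sqrt n).
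\]
By a union bound over $S$, with positive probability we never stop.
\end{proof}

\section{Absorbing with octahedra}\label{sec:absorb}

\subsection{Two gadgets}
Let $O$ be the octahedron on the pairs $\{x_i,y_i\}$, for $0\le i\le k$. Its simplices are the transversals of these pairs. Call a transversal \emph{even} or \emph{odd} according to the number of vertices $y_i$ in it. Every edge of $O$ lies in exactly one transversal of each parity. So the even simplices decompose $O$, and so do the odd ones.

For the first gadget, let $e:=\{x_1,\dots,x_k\}$ and take $e\cup\{x_0,y_0\}$ as the root set. The edges of $O$ inside the root set form the base $B:=\{e\}\cup C(e,x_0)\cup C(e,y_0)$. We call $T:=O\setminus B$ a \emph{switch} between the cones $C(e,x_0)$ and $C(e,y_0)$. Omitting $e\cup\{x_0\}$ from the even simplices, or $e\cup\{y_0\}$ from the odd ones, shows the following.

\begin{proposition}\label{switch}
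Both $T\cup C(e,y_0)$ and $T\cup C(e,x_0)$ are decomposable.\qed
\end{proposition}

For the second gadget, take $Q:=\{x_0,\dots,x_k\}$ as the root set and $\partial Q$ as the base. We call $P:=O\setminus\partial Q$ a \emph{shell} around $Q$. For each $e=Q\setminus\{x_i\}$, let $P^e:=C(e,y_i)$. These $k+1$ cones are edge-disjoint subgraphs of $P$. Omitting $Q$ from the even simplices, or the $k+1$ sets $(Q\setminus\{x_i\})\cup\{y_i\}$ from the odd ones, shows the following.

\begin{proposition}\label{shell}
Both $P$ and $P\setminus\bigcup_{e\in\partial Q}P^e$ are decomposable.\qed
\end{proposition}

Note that neither proposition uses $e$, or any edge of $\partial Q$. This is what allows us to simulate simplices which are not present in the host.

\subsection{The absorber}
We need the refined omni-absorber theorem, which we state for simplices.

\begin{theorem}[Delcourt and Postle~\cite{DPref}]\label{omni}
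For every $k$ there is a constant $c_k$ such that the following holds for large $n$. Let $X$ be a $\theta$-bounded $k$-graph on $V$, where $n^{-1/k}\log n\le\theta\le1/c_k$. Then there are a $c_k\theta$-bounded $k$-graph $A_0$ on $V$, edge-disjoint from $X$, and a family $\mathcal F$ of simplices of $X\cup A_0$ such that
\begin{itemize}
\item[\rm(i)] every edge lies in at most $c_k$ members of $\mathcal F$, and
\item[\rm(ii)] for every divisible $L\subseteq X$, some subfamily of $\mathcal F$ decomposes $L\cup A_0$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{absorber}
Let $n$ be large, let $G$ be a $k$-graph on $V$ with $\delta_{k-1}(G)\ge(1-\delta_0)n$, and let $R\subseteq G$ be sparse. Then there is a sparse $A\subseteq G\setminus R$ such that $A\cup L$ is decomposable for every divisible $L\subseteq R$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{embed} four times, always with $\theta$ a constant multiple of $n^{-\rho}$. Each time the host is $G$ or the complete $k$-graph, with a sparse $k$-graph removed. A new vertex of a cone, shell or switch lies in at most $k2^{k-1}$ edges, and $k2^{k-1}\delta_0=1/12$. So if we embed the new vertices one by one, each has at least $n/2$ possible images. We may therefore take $\gamma=2^{-h}$, and each application uses a sparse set of edges.

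First choose edge-disjoint cones over the edges of $R$ in the complete $k$-graph, avoiding $R$. Together with $R$ they form a sparse decomposable $k$-graph $X\supseteq R$. Let $A_0$ and $\mathcal F$ be given by Theorem~\ref{omni}, and put $Y:=X\cup A_0$. Since $\rho<1/k$, the $k$-graph $Y$ is sparse. By (i), so is $\sum_{Q\in\mathcal F}\partial Q$. The edges of $Y\setminus R$ serve only as labels, and need not belong to $G$.

In three further rounds we choose the following subgraphs of $G\setminus R$, all pairwise edge-disjoint:
\begin{itemize}
\item[(a)] a cone $C_e$ over each $e\in Y$;
\item[(b)] a shell $P_Q$ around each $Q\in\mathcal F$;
\item[(c)] a switch $T_{Q,e}$ between $C_e$ and $P_Q^e$, for each $Q\in\mathcal F$ and $e\in\partial Q$.
\end{itemize}
In (c) the two cones are edge-disjoint, so their apexes are distinct. Moreover, by (i), each $e\in Y$, each cone $C_e$ and each cone $P^e_Q$ occurs in at most $c_k$ of the bases in (c). So these bases have a sparse sum, as Lemma~\ref{embed} requires. Let $A$ be the union of everything chosen in (a)--(c).

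For $Q\in\mathcal F$, let $W_Q:=P_Q\cup\bigcup_{e\in\partial Q}T_{Q,e}$. We claim that
\begin{equation}\label{modes}
W_Q\quad\text{and}\quad W_Q\cup\bigcup_{e\in\partial Q}C_e\quad\text{are both decomposable.}
\end{equation}
Indeed, the first $k$-graph splits into $P_Q\setminus\bigcup_eP_Q^e$ and the $k$-graphs $T_{Q,e}\cup P_Q^e$. The second splits into $P_Q$ and the $k$-graphs $T_{Q,e}\cup C_e$. All these pieces are decomposable by Propositions~\ref{switch} and~\ref{shell}.

Now let $L\subseteq R$ be divisible. For each $e\in L$, use the simplex $\{e\}\cup C_e$. As $X\setminus L$ is divisible, some $\mathcal D\subseteq\mathcal F$ decomposes $(X\setminus L)\cup A_0=Y\setminus L$. Use the second decomposition in~\eqref{modes} for each $Q\in\mathcal D$, and the first for each $Q\in\mathcal F\setminus\mathcal D$. This covers every $W_Q$, and every cone $C_e$ with $e\in Y\setminus L$, exactly once. So we have decomposed $A\cup L$.
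\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{main}}
Fix $\eps>0$, let $n$ be large, and let $G$ be a divisible $k$-graph on $V$ with $\delta_{k-1}(G)\ge(1-\delta_0+\eps)n$.

Form $R$ by selecting each edge of $G$ independently with probability $n^{-\rho}$. Every edge $e\in G$ has at least $3n/4$ cones in $G$, and these are pairwise edge-disjoint. By Chernoff's inequality we can therefore fix a sparse $R$ in which every $e\in G$ has at least $n^{1-k\rho}/2$ cones. Let $A$ be given by Lemma~\ref{absorber}. Taking $L=\emptyset$ shows that $A$ is divisible.

The $k$-graph $G\setminus(R\cup A)$ has minimum codegree at least $(1-\delta_0)n$. By Corollary~\ref{approx}, we can cover it by edge-disjoint simplices, apart from an $n^{-3(k+1)\rho}$-bounded subgraph $L_1$. Apply Lemma~\ref{embed} with $\theta=n^{-3(k+1)\rho}$ and $\gamma=n^{-k\rho}/2$ to find edge-disjoint cones in $R$ over the edges of $L_1$. These complete the edges of $L_1$ to simplices. Let $L$ be the unused part of $R$. It arises from $G$ by removing $A$ and some edge-disjoint simplices, so it is divisible. Hence $A\cup L$ is decomposable, and so is $G$.\qed

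\section{A parity obstruction}\label{sec:parity}

Assign labels $\lambda(x)\in\F_2^k$ to the vertices $x\in V$, using all labels as equally as possible. Let $f(x)$ be the first coordinate of $\lambda(x)$, and write $\lambda(S):=\sum_{x\in S}\lambda(x)$. Let $G_0$ consist of the $k$-sets $S$ with $\lambda(S)\ne0$. Then $\delta_{k-1}(G_0)\ge(1-2^{-k})n-O(1)$. For a $(k+1)$-set $K$, define
\[
g(K):=\sum_{x\in K}f(x)\,\mathbf 1_{\{\lambda(K\setminus\{x\})=0\}}\in\F_2.
\]
Clearly $g$ vanishes on the simplices of $G_0$. The point is that the sum of $g$ over a decomposition depends only on the $k$-graph being decomposed.

\begin{lemma}\label{invariant}
There is an additive map $I$ from the group of divisible vectors to $\F_2$ such that $I(\partial K)=g(K)$ for every $(k+1)$-set $K$.
\end{lemma}

\begin{proof}
For $T\subseteq V$, let $a(T)\in\F_2$ be the number of subsets $T'\subseteq T$ with $\lambda(T')=0$, taken modulo $2$. By M\"obius inversion, $\mathbf 1_{\{\lambda(S)=0\}}=\sum_{T\subseteq S}a(T)$. Therefore
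\[
g(K)=\sum_{U\subseteq K}b(U),\qquad\text{where}\quad b(U):=\sum_{x\in U}f(x)\,a(U\setminus\{x\}).
\]
The zero-sum subsets of $T$ form a vector space over $\F_2$. So $a(T)=1$ precisely when the labels of the vertices of $T$ are linearly independent. If $|T|=k$, this says that $a(T)$ is the determinant of these labels. By Laplace expansion, if $|K|=k+1$, then $b(K)$ is the determinant of the matrix with columns $(f(x),\lambda(x))$, for $x\in K$. This matrix has two equal rows, so $b(K)=0$.

For divisible $J$, put
\[
I(J):=\sum_{|U|\le k}b(U)\,\frac{d_J(U)}{k+1-|U|}\pmod 2.
\]
This is additive. If $J=\partial K$, then the fraction equals $1$ for $U\subset K$ and $0$ otherwise. So $I(\partial K)=g(K)-b(K)=g(K)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Let $n$ be large with $n\equiv k-1\pmod{(k+1)!}$. For $i<k$, the product $(n-i)\cdots(n-k+1)$ is a multiple of $(k+1-i)!$. So $k+1-i$ divides $\binom{n-i}{k-i}$, and $\clique n$ is divisible.

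Let $S$ consist of $k$ vertices with label $0$. Choose vertices $x$ and $x'$ with non-zero labels such that $f(x)=1$ and $f(x')=0$. The cones $C:=C(S,x)$ and $C':=C(S,x')$ lie in $G_0$. We have $g(S\cup\{x\})=1$ and $g(S\cup\{x'\})=0$.

We next make $G_0':=G_0\setminus C'$ divisible by deleting a sparse subgraph. Split the edges of $G_0'$ at random into $M:=7k2^k$ parts $J_1,\dots,J_M$. With high probability each $\clique n\setminus J_i$ has minimum codegree at least $(1-\delta_0)n$. By Corollary~\ref{approx}, there are then sparse $k$-graphs $L_i$ such that each $\clique n-J_i-L_i$ is decomposable. Thus each $J_i+L_i$ is divisible. Writing $L$ for the sparse multi-$k$-graph $\sum_iL_i$, we see that $G_0'+L$ is divisible.

Every $k$-set has at least $(1-k2^{-k})n-O(1)\ge n/3$ cones in $G_0'\setminus C$. By Lemma~\ref{embed}, there are edge-disjoint cones in $G_0'\setminus C$, one over each edge of $L$ counted with multiplicity, whose union $D$ is sparse. Now $L+D$ is a sum of simplices. Hence
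\[
G_1:=G_0'\setminus D=(G_0'+L)-(L+D)
\]
is divisible. It contains $C$ and avoids $C'$. So
\[
G_2:=(G_1\setminus C)\cup C'=G_1-\partial(S\cup\{x\})+\partial(S\cup\{x'\})
\]
is also a divisible subgraph of $G_0$. Both $G_1$ and $G_2$ have minimum codegree at least $(1-2^{-k}-o(1))n$.

By Lemma~\ref{invariant}, $I(G_1)\ne I(G_2)$, whereas every decomposable subgraph of $G_0$ has $I=0$. So one of $G_1$ and $G_2$ is not decomposable.
\end{proof}

\section{An obstruction to fractional decompositions}\label{sec:space}

\subsection{From weightings to hypergraphs}
Let $\Omega$ be a finite set of colours, let $r>k$, and let $w:\Omega^k\to\R$ be symmetric. For $y\in\Omega^r$, let $\widehat w(y)$ be the sum of $w$ over the $\binom rk$ subsequences of $y$ of length $k$. We write $\E$ for the uniform average over sequences of colours, and $w^+:=\max\{w,0\}$.

\begin{lemma}\label{barrier}
If $\widehat w\ge0$ on $\Omega^r$ and $\E w^+>0$, then $1-\delta^*_{\clique r}\le\E w/\E w^+$.
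\end{lemma}

\begin{proof}
We may assume that the ratio is less than $1$. Fix $\delta$ with $\E w/\E w^+<\delta<1$. Colour $V$ as equally as possible, and give each $k$-set the weight that $w$ assigns to its colours. Form $G$ from $\clique n$ by deleting each $k$-set of positive weight independently with probability $\delta$. With high probability $\delta_{k-1}(G)\ge(1-\delta-o(1))n$, and the total weight of $G$ is
\[
\big(\E w-\delta\,\E w^++o(1)\big)\binom nk<0.
\]
Every copy of $\clique r$ has non-negative weight, so $G$ has no fractional decomposition.
\end{proof}

For the rest of this section $r=k+1$. In this case it suffices for $\widehat w$ to be small on average.

\begin{corollary}\label{twosided}
If $w$ is not identically zero, then
\[
1-\delta^*_{\sx}\le\frac{2(|\Omega|+1)}{k+1}\cdot\frac{\E|\widehat w|}{\E|w|}.
\]
\end{corollary}

\begin{proof}
Replacing $w$ by $-w$ if necessary, assume that $\E w\ge0$. Let
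\[
w_*(y):=w(y)+\frac1{k+1}\sum_{c\in\Omega}|\widehat w(y,c)|.
\]
Then $\widehat{w_*}\ge\widehat w+|\widehat w|\ge0$ and $\E w_*^+\ge\E w^+\ge\E|w|/2$. Since $\E w=\E\widehat w/(k+1)$, we also have $\E w_*\le(|\Omega|+1)\E|\widehat w|/(k+1)$. Now apply Lemma~\ref{barrier} to $w_*$.
\end{proof}

\subsection{Sums of sparse random signs}
Let $k\ge6$, and put
\[
m:=\lfloor k/6\rfloor,\qquad q:=k^2,\qquad\eta:=\binom{3m}m\Big/\binom{4m}{2m}.
\]
Fix an integer $a$ with $2m\le a\le k-4m$, and let $p:=1/\binom{a+m}a$. Give the $a$-subsets $T$ of $[q]$ independent values $\xi(T)$, equal to each of $1/p$ and $-1/p$ with probability $p/2$, and to $0$ otherwise. For a sequence of length $a$, let $\xi$ be the value of its set of entries if these are distinct, and $0$ if they are not. For $x\in[q]^\ell$ with $\ell\ge a$, let $u(x)$ be the average of $\xi$ over the $\binom\ell a$ subsequences of $x$ of length $a$. By double counting, if $\ell>a$, then
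\begin{equation}\label{average}
\sum_{i=1}^\ell u(x_1,\dots,x_{i-1},x_{i+1},\dots,x_\ell)=\ell\,u(x).
\end{equation}
Let $N(j)$ be the average of $|u|$ over $[q]^{a+j}$. Write $\E_\xi$ for expectation over the random values.

\begin{lemma}\label{cutoff}
We have $\E_\xi N(0)\le1$, \ $\E_\xi N(m)\ge1/(2\ee)$ \ and \ $\E_\xi N(2m+1)\le\sqrt{\ee\eta}$.
\end{lemma}

\begin{proof}
The first bound holds since $\E_\xi|\xi(T)|=1$.

At least half of the sequences in $[q]^{a+m}$ have distinct entries. For such a sequence $x$, the value $u(x)$ is an average of $1/p$ independent terms. With probability $(1-p)^{1/p-1}\ge1/\ee$, exactly one term is non-zero, and then $|u(x)|=1$. This gives the second bound.

For the third, let $\ell:=a+2m+1$ and let $x\in[q]^\ell$ be uniformly random. Consider $a$-sets $I,I'\subseteq[\ell]$ with $|I\setminus I'|=i$. The product $\xi(x_I)\xi(x_{I'})$ has $\xi$-expectation $1/p$ if $x_I$ and $x_{I'}$ list the same $a$ distinct colours, and $0$ otherwise. The former event has probability at most $i!/q^i$. Hence
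\[
\E_\xi\E\,u(x)^2\le\frac1{p\binom\ell a}\sum_{i\ge0}\binom ai\binom{2m+1}i\frac{i!}{q^i}
\le\frac{\exp(a(2m+1)/q)}{p\binom\ell a}\le\frac{\ee}{p\binom\ell a}.
\]
As $a\ge2m$, we have
\[
p\binom\ell a=\prod_{i=m+1}^{2m+1}\frac{a+i}i\ge\prod_{i=m+1}^{2m}\frac{2m+i}i=\frac1\eta.
\]
The bound now follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{frac}}
The bound is trivial for $k<6$, so let $k\ge6$. Let $\Omega$ be the disjoint union of two copies $\Omega_1,\Omega_2$ of $[q]$. Put $a_1:=2m$ and $a_2:=k-4m$, so that $k=a_1+a_2+2m$. For $i=1,2$, carry out the construction above on $\Omega_i$ with $a=a_i$, independently. Call the resulting functions $u_i$ and $N_i$.

For a sequence $y$ of colours, let $y^i$ be the subsequence of entries in $\Omega_i$. If $y\in\Omega^k$ and $y^1$ has length $a_1+j$ with $0\le j\le2m$, then $y^2$ has length $a_2+2m-j$, and we set
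\[
w(y):=(-1)^j\,2^k\binom k{a_1+j}^{-1}u_1(y^1)\,u_2(y^2).
\]
Set $w(y):=0$ for all other $y$. Since $y^1$ has length $\ell$ with probability $2^{-k}\binom k\ell$, we get
\begin{equation}\label{wnorm}
\E|w|=\sum_{j=0}^{2m}N_1(j)N_2(2m-j)\ge N_1(m)N_2(m).
\end{equation}

Now let $y\in\Omega^{k+1}$, and suppose that $y^1$ has length $\ell=a_1+j$. Then $\widehat w(y)=0$ unless $0\le j\le2m+1$. In this range,~\eqref{average} gives
\[
\widehat w(y)=(-1)^j\,2^k\,u_1(y^1)u_2(y^2)\bigg(\frac{k+1-\ell}{\binom k\ell}\,\mathbf 1_{\{j\le2m\}}-\frac{\ell}{\binom k{\ell-1}}\,\mathbf 1_{\{j\ge1\}}\bigg).
\]
Both fractions equal $(k+1)/\binom{k+1}\ell$. So $\widehat w(y)$ vanishes unless $j=0$ or $j=2m+1$, and
\begin{equation}\label{hatnorm}
\E|\widehat w|=\frac{k+1}2\big(N_1(0)N_2(2m+1)+N_1(2m+1)N_2(0)\big).
\end{equation}

By Lemma~\ref{cutoff} and independence, the $\xi$-expectation of~\eqref{wnorm} is at least $1/(4\ee^2)$, and that of~\eqref{hatnorm} is at most $(k+1)\sqrt{\ee\eta}$. Since $4\ee^{5/2}<49$, some outcome satisfies
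\[
\E|\widehat w|<49(k+1)\sqrt\eta\;\E|w|.
\]
In particular $w\ne0$ for this outcome. Corollary~\ref{twosided} now gives
\[
1-\delta^*_{\sx}\le98(2k^2+1)\sqrt\eta\le200k^2\sqrt\eta.
\]
Finally, $\binom{3m}m\le(27/4)^m$ and $\binom{4m}{2m}\ge16^m/k$, so $\eta\le k(3/4)^{3m}$. As $m\ge(k-5)/6$ and $(4/3)^{5/4}<3/2$, it follows that $1-\delta^*_{\sx}\le300k^{5/2}(3/4)^{k/4}$.\qed

\section{Proof of Corollary~\ref{allr}}\label{sec:allr}

Write $\eps:=1-\delta^*_{\clique r}$. The lower bound on $\eps$ follows from the first inequality in~\eqref{old}, since $2\cdot3^k\binom rk^2\le(6\ee^2r^2/k^2)^k\le(2r/k)^{6k}$.

For the upper bound, first note that $\eps\le1/2$. Indeed, colour half of the vertices red, and take as edges the $k$-sets with an odd number of red vertices. Then every simplex is monochromatic, so an edge with exactly one red vertex lies in no clique on more than $k$ vertices. Together with Theorem~\ref{frac}, this gives an absolute constant $c'>0$ such that $\eps\le32^{-c'k}$ for all $r>k\ge2$. If $r\le16k$, it follows that $\eps\le(k/2r)^{c'k}$.

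Suppose then that $r>16k$. Let $s:=\lfloor k/2\rfloor$ and $\Omega:=\{-1,1\}$, and write $\chi_T(y):=\prod_{i\in T}y_i$. Define
\[
w:=\sum_{T,T'\subseteq[k],\ |T|=|T'|=s}\binom{r-|T\cup T'|}{k-|T\cup T'|}^{-1}\chi_T\,\chi_{T'}.
\]
Then $\widehat w=\big(\sum_{T\subseteq[r],\,|T|=s}\chi_T\big)^2\ge0$, and so $\E w=\binom rs/\binom rk$. Moreover,
\[
2\,\E w^+\ge\E|w|\ge\E\big(w\chi_{[2s]}\big)=\binom{2s}s\Big/\binom{r-2s}{k-2s}.
\]
By Lemma~\ref{barrier},
\[
\eps\le\frac{2\binom rs\binom{r-2s}{k-2s}}{\binom rk\binom{2s}s}=\frac{2\binom k{2s}}{\binom{r-s}s}\le2k\Big(\frac kr\Big)^s\le\Big(\frac{6k}r\Big)^s\le\Big(\frac k{2r}\Big)^{k/12},
\]
where the last step uses $r>16k$ and $s\ge k/3$. So we may take $c:=\min\{c',1/12\}$.\qed

\begin{thebibliography}{99}

\bibitem{BKLMO} B.~Barber, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus, Fractional clique decompositions of dense graphs and hypergraphs, \emph{J. Combin. Theory Ser. B} \textbf{127} (2017), 148--186.

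\bibitem{DHLP} M.~Delcourt, C.~Henderson, T.~Lesgourgues and L.~Postle, Beyond Nash-Williams: counterexamples to clique decomposition thresholds for all cliques larger than triangles, preprint (2025).

\bibitem{DKP} M.~Delcourt, T.~Kelly and L.~Postle, Clique decompositions in random graphs via refined absorption, preprint (2024).

\bibitem{DLP} M.~Delcourt, T.~Lesgourgues and L.~Postle, Fractional clique decompositions of dense hypergraphs, preprint (2025).

\bibitem{DPref} M.~Delcourt and L.~Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{DPNW} M.~Delcourt and L.~Postle, A proof of Nash-Williams' conjecture, arXiv:2606.11178.

\bibitem{Dukes} P.~Dukes, Rational decomposition of dense hypergraphs and some related eigenvalue estimates, \emph{Linear Algebra Appl.} \textbf{436} (2012), 3736--3746; corrigendum, \textbf{467} (2015), 267--269.

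\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} \textbf{284} (2023), no.~1406.

\bibitem{GKO} S.~Glock, D.~K\"uhn and D.~Osthus, Extremal aspects of graph and hypergraph decomposition problems, in \emph{Surveys in Combinatorics 2021}, Cambridge University Press, 2021.

\bibitem{GJ} J.~E.~Graver and W.~B.~Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} \textbf{15} (1973), 75--90.

\bibitem{HP} C.~Henderson and L.~Postle, On the hypergraph Nash-Williams' conjecture, preprint.

\bibitem{K14} P.~Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{K24} P.~Keevash, A short proof of the existence of designs, arXiv:2411.18291.

\bibitem{KMV} A.~Kostochka, D.~Mubayi and J.~Verstra\"ete, On independent sets in hypergraphs, \emph{Random Structures Algorithms} \textbf{44} (2014), 224--239.

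\bibitem{Mont} R.~Montgomery, Fractional clique decompositions of dense graphs, \emph{Random Structures Algorithms} \textbf{54} (2019), 779--796.

\bibitem{Sid} A.~Sidorenko, Extremal problems on the hypercube and the codegree Tur\'an density of complete $r$-graphs, \emph{SIAM J. Discrete Math.} \textbf{32} (2018), 2667--2674.

\bibitem{Wild} P.~Wild, \emph{High-dimensional expansion and crossing numbers of simplicial complexes}, PhD thesis, Institute of Science and Technology Austria, 2022.

\end{thebibliography}

\end{document}
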